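\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\def\TT{\mathbb T}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\EE{\mathbb E}
\def\cU{\mathcal U}\def\cL{\mathcal L}\def\cA{\mathcal A}
\def\ep{\epsilon}\def\pa{\partial}\def\ph{\varphi}

\title{\textbf{Large Deviation Principle for the Kipnis--Marchioro--Presutti Model}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the full sample path large deviation principle for the energy and the current of the Kipnis--Marchioro--Presutti model on a ring, from an arbitrary initial measure. The rate function is the one predicted by macroscopic fluctuation theory. The proof works with the stochastic equation for the distribution function of the energy.
\end{abstract}

\section{Introduction}

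The Kipnis--Marchioro--Presutti (KMP) model \cite{KMP} is a basic stochastic model of heat conduction. Each site of a chain carries an energy, and at random times two neighbors split their total energy uniformly at random. Background on such systems can be found in Kipnis and Landim \cite{KL} and in the survey \cite{MFT}. On a ring of $N$ sites and in diffusive time, the empirical energy measure $\pi^N$ converges to a solution of $\pa_t\rho=\frac12\pa_x^2\rho$.

The large deviation principle (LDP) measures how unlikely any other evolution is; see \cite{DZ,FK} for the general theory. Macroscopic fluctuation theory predicts that
\begin{equation}\label{pred}
P(\pi^N\approx\rho)\approx\exp\Big(-\frac N2\inf\Big\{\iint v^2:\ \pa_t\rho=\tfrac12\pa_x^2\rho-\pa_x(v\rho)\Big\}\Big).
\end{equation}
This functional was derived in 2005 by Bertini, Gabrielli and Lebowitz \cite{BGL}, for the chain with reservoirs. It underlies the predicted dynamical phase transition of the current on a ring \cite{BDGJL,HG,ZM} and the exact solution in \cite{BSM}. To our knowledge, matching upper and lower bounds have not been proved. The change of measure for regular paths goes back to \cite{BGL}. We also recall, but were unable to consult, a preprint of Heydecker on this restricted lower bound and on singular paths of finite cost in dimensions $d\ge2$.

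LDP for hydrodynamic limits is usually obtained by the method of Kipnis, Olla and Varadhan \cite{KOV}. It needs a superexponential replacement of microscopic quantities by functions of the density, and an approximation of finite cost paths by regular ones. The approximation was carried out for exclusion processes in \cite{QRV,BLM} and for zero-range processes by Fehrman and Gess \cite{FG}; see also Gess and Heydecker \cite{GH}. Such steps are not formalities: for Kac's particle system the predicted rate function is wrong \cite{Hey}.

Neither step is available for KMP. The mobility $\rho^2$ is quadratic, while the equilibrium tails are only exponential, and the replacement estimate is false. For instance, if all the energy sits at one site, it stays there for a time $1/N$ with probability $e^{-2N}$, and this adds a term of order one to the quadratic variation. Moreover, the functional in (\ref{pred}) is not convex, and a drift in $L^2(dt\,dx)$ is supercritical for the heat equation, even in one dimension.

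In this paper we prove (\ref{pred}) on the ring, jointly with the current, for every initial measure. Atoms and empty regions are allowed. Reservoirs and higher dimensions are not treated. We take our plan from Fatheddin and Xiong \cite{FX}, who studied super-Brownian motion and the Fleming--Viot process using \cite{Xio}. The measure is replaced by its distribution function, which solves a stochastic equation pathwise. The LDP is proved for that equation, with a rate function given by its controlled version, and is then transferred to the measure. In \cite{FX}, solutions with the same control are identified. We instead prove an approximation theorem for the controlled equation, so that neither a quotient nor uniqueness is needed. Monotonicity and boundedness of the distribution function are what overcome both difficulties above.

\section{Notations and Main Results}

Fix $T>0$, let $\TT=\RR/\ZZ$, and write $\iint$ for the integral over $[0,T]\times\TT$. The energies are $\xi_i\ge0$, $i\in\ZZ/N\ZZ$. Each bond $(i,i+1)$ rings at rate $N^2$, and then $(\xi_i,\xi_{i+1})$ is replaced by $(\Theta s_i,(1-\Theta)s_i)$. Here $s_i=\xi_i+\xi_{i+1}$, and $\Theta$ is a fresh uniform variable on $[0,1]$. We denote the generator by $N^2\cL$. The dynamics is linear and conserves energy, so we normalize $\sum_i\xi_i=N$. Then
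\[\pi^N_t=\frac1N\sum_i\xi_i(t)\delta_{i/N}\]
lies in $\mathcal P(\TT)$, the space of probability measures with the weak topology.

The distribution function $(u_i)_{i\in\ZZ}$ satisfies $u_i-u_{i-1}=\xi_i/N$ and evolves by
\begin{equation}\label{sde}
u_i(t)=u_i(0)+\int_0^t\!\!\int_0^1\big[a\,u_{i+1}+(1-a)u_{i-1}-u_i\big](s-)\,\mathcal N_i(ds\,da),
\end{equation}
where $\mathcal N_i$, $i\in\ZZ/N\ZZ$, are independent Poisson measures of intensity $N^2ds\,da$. This is a periodic form of the adjacent walk on the simplex \cite{CLL}. The energy that has crossed the bond $(i,i+1)$ is $N(u_i(0)-u_i(t))$. Equation (\ref{sde}) has a pathwise unique solution, and it obeys a \emph{maximum principle}: for two solutions with the same noise, $\max_i|u_i-u_i'|$ does not increase.

Let $\cU$ be the set of nondecreasing $u:\RR\to\RR$ with $u(x+1)=u(x)+1$, identified when equal a.e. We use the norm $\|\cdot\|$ of $L^1(0,1)$, for which closed balls of $\cU$ are compact. For paths, put $d(u,u')=\sup_t\|u(t)-u'(t)\|$. The process $u^N(t,x)=u_{\lfloor Nx\rfloor}(t)$ takes values in $\cU$, and $\pa_xu^N=\pi^N$.

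\begin{definition}
A path $u\in C([0,T];\cU)$ has control $v\in L^2([0,T]\times\TT)$ if $\rho=\pa_xu$ belongs to $L^2([0,T]\times\TT)$ and, in the sense of distributions,
\begin{equation}\label{ctrl}
\pa_tu=\tfrac12\pa_x^2u-v\,\pa_xu.
\end{equation}
Let $I(u)$ be the minimum of $\frac12\iint v^2$ over the controls of $u$, and let $I=\infty$ on all other paths. We call $u$ regular if it is smooth and $\rho>0$ on $[0,T]\times\TT$.
\end{definition}

\begin{theorem}\label{T1}
If $I(u)<\infty$, there are regular paths $u^{(n)}$ with $d(u^{(n)},u)\to0$ and $\limsup_nI(u^{(n)})\le I(u)$.
\end{theorem}

\begin{theorem}\label{T2}
Suppose that $u^N(0)$ is deterministic and converges to $F\in\cU$. Then $\{u^N\}$ satisfies the LDP with speed $N$ in the Skorokhod space $D([0,T];\cU)$. The rate function is good, and it equals $I(u)$ if $u(0)=F$ and $\infty$ otherwise.
\end{theorem}

To state the result for the energy, put, for smooth $H$ on $[0,T]\times\TT$,
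\[L_H(\pi)=\langle\pi_T,H_T\rangle-\langle\pi_0,H_0\rangle-\int_0^T\langle\pi_t,\pa_tH+\tfrac12\pa_x^2H\rangle\,dt.\]

\begin{theorem}\label{T3}
Suppose that $\pi_0^N$ is deterministic and converges to $\nu\in\mathcal P(\TT)$. Then $\{\pi^N\}$ satisfies the LDP with speed $N$ in $D([0,T];\mathcal P(\TT))$, with good rate function
\begin{equation}\label{rate}
\mathcal I(\pi)=\sup_H\Big\{L_H(\pi)-\frac12\iint\rho^2(\pa_xH)^2\Big\}
\end{equation}
if $\pi$ is continuous, $\pi_0=\nu$ and $\pi_t(dx)dt=\rho\,dx\,dt$ with $\rho\in L^2$. Otherwise $\mathcal I(\pi)=\infty$.
\end{theorem}

Section 3 contains the estimates for (\ref{sde}), and the three theorems are proved in Sections 4, 5 and 6. The letters $c,C$ stand for positive constants that may differ between occurrences.

\section{Regularity of the Stochastic Equation}

We work under the assumption of Theorem \ref{T2}. Energy can condense at a point with probability $e^{-O(N)}$. We show that condensates cannot travel quickly at this cost, and that they therefore occupy a removable set. The starting point is a discrete counterpart of Moser's logarithmic estimate \cite{Mos}. Put
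\[\gamma(z)=\EE\big(1+\Theta(z-1)\big)^{-1/4}-1,\qquad z>0.\]

\begin{lemma}\label{log}
Let $B$ be a block of fewer than $N$ consecutive integers. Let $\chi_i\in[0,1]$ vanish outside $B$ and at its endpoints. For a level $k$, put $D_i=u_i-k$ and $\Phi=\prod_{i\in B}D_i^{-\chi_i^2/4}$. If $D>0$ on $B$, then
\begin{equation}\label{gen}
\frac{\cL\Phi}{\Phi}\le\Gamma:=\sum_i\Big[3(\chi_{i+1}-\chi_i)^2-\tfrac12\chi_i^2\,\gamma(D_{i+1}/D_i)^2\Big].
\end{equation}
\end{lemma}

\begin{proof}
An update at $i$ multiplies $D_i$ by
\[y=1+(1-\Theta)(D_{i-1}/D_i-1)+\Theta(D_{i+1}/D_i-1).\]
We have $y^{-\chi_i^2/4}-1\le\chi_i^2g(y)$ with $g(y)=y^{-1/4}-1$. Since $g$ is convex, $g(1+a+b)\le g(1+a)+g(1+b)$ for $a\le0\le b$. As $D$ is nondecreasing, it follows that
\[\cL\Phi/\Phi\le\sum_i\big[\chi_i^2\gamma(z_i)+\chi_{i+1}^2\gamma(1/z_i)\big],\qquad z_i=D_{i+1}/D_i\ge1.\]
By Jensen's inequality, $(1+\gamma(z))^2\le\EE(1+\Theta(z-1))^{-1/2}=2/(1+\sqrt z)$. Adding this for $z$ and $1/z$ gives
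\[\gamma(z)+\gamma(1/z)\le-\tfrac12\gamma(z)^2-\tfrac12\gamma(1/z)^2.\]
Write $h=|\chi_{i+1}-\chi_i|$ and $\tilde\gamma=\gamma(1/z_i)\in[0,\frac13]$. The $i$th summand is at most
\[-\tfrac12\chi_i^2\gamma(z_i)^2-\tfrac12\chi_i^2\tilde\gamma^2+(2\chi_ih+h^2)\tilde\gamma\le-\tfrac12\chi_i^2\gamma(z_i)^2+3h^2.\qedhere\]
\end{proof}

Consequently, if $k$ is known at time $s$, the process
\begin{equation}\label{sup}
\frac{\Phi(t)}{\Phi(s)}\exp\Big(-N^2\int_s^t\Gamma\,dr\Big),\qquad t\ge s,
\end{equation}
stopped no later than when $\min_BD$ falls below a given positive number, is a positive supermartingale. A product of such processes, run on disjoint space-time rectangles, is also a supermartingale, since no two factors jump together.

For an interval $B$, say that a path $u$ \emph{$m$-sweeps} the rectangle $[s,s']\times B$ if, for some $t\in[s,s']$,
\[\sup_Bu(t)<\inf_Bu(s)-m\qquad\mbox{or}\qquad\inf_Bu(t)>\sup_Bu(s)+m.\]
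The extrema are essential ones.

\begin{lemma}\label{sweep}
For $m\in(0,1)$ and $A>0$ there is $\theta\in(0,1)$ with the following property. Take $n$ rectangles in $[0,T]\times\TT$ with disjoint interiors, of width $r\le\frac12$ and duration at most $\theta r^2$. For large $N$, uniformly in the initial state, the probability that $u^N$ $m$-sweeps all of them is at most $e^{-nArN}$.
\end{lemma}

\begin{proof}
Consider one rectangle $[s,s']\times B$ and the first alternative. The second reduces to it by the symmetry $u_i\mapsto-u_{-i}$. We use the sites $i$ with $[i/N,(i+1)/N)\subset B$. Let $b$ be the value of $u(s)$ at the first of them, and let $\sigma$ be the first time after $s$ at which all of them are below $b-m$. On the event $\sigma\le s'$, the sequence $u_i^*=\min_{[s,\sigma]}u_i$ is nondecreasing, with values in $[b-2,b-m)$.

Divide the sites into $L$ blocks of nearly equal size, where $L>6/m$ is even. On at least $L/2$ blocks, $u^*$ varies by at most $4/L$. Select $L/2$ such blocks. For each, choose $k\in b+\ZZ/L$ so that $u^*-k\in[1/L,2/L)$ at its first site. On this block, $D=u-k$ has three properties. It is at least $m$ at time $s$. It is at least $1/L$ throughout $[s,\sigma]$. It is at most $6/L$ when the last site of the block attains its minimum.

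Take $\chi=1$ on the middle half of the block, with increments at most $CL/(Nr)$. Stop (\ref{sup}) when $\max D\le6/L$, or $\min D<1/L$, or $t=s'$. By the three properties, its final value is at least
\[\exp\Big(\frac{Nr}{9L}\log\frac{mL}6-C\theta rLN\Big).\]
The product over all selected blocks of all rectangles is therefore at least
\[\exp\Big(nrN\Big[\frac1{18}\log\frac{mL}6-C\theta L^2\Big]\Big).\]
Choose $L$ and then $\theta$ so that the bracket exceeds $A+1$. The number of possible choices of alternatives, blocks and differences $k-b$ is bounded independently of $N$. Markov's inequality for each fixed choice completes the proof.
\end{proof}

\begin{lemma}\label{tight}
The family $\{u^N\}$ is exponentially tight. For every $M$, each discontinuous path has a neighborhood of probability at most $e^{-MN}$ for large $N$. For every $\lambda>0$ and large $N$,
\begin{equation}\label{mom}
\EE\exp\big(\lambda N\sup_t\|u^N(t)\|\big)\le e^{C(\lambda)N}.
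\end{equation}
\end{lemma}

\begin{proof}
Divide $\TT$ into arcs of length $r$. If none is $m$-swept during $[0,h]$, then for $t\le h$,
\[u^N(0,x-2r)-m\le u^N(t,x)\le u^N(0,x+2r)+m\quad\mbox{a.e.},\]
so $\|u^N(t)-u^N(0)\|\le2m+4r$. By Lemma \ref{sweep}, for all $\kappa,M>0$ there is thus $h>0$ such that, for large $N$ and every initial state,
\[P\big(\sup_{t\le h}\|u^N(t)-u^N(0)\|>\kappa\big)\le e^{-MN}.\]
With the Markov property, this gives superexponential control of the modulus of continuity and of $\sup_t\|u^N(t)\|$. The first two assertions follow by the usual criterion \cite[Chapter 4]{FK}.

For (\ref{mom}), take $\kappa=1$ and consider the successive times at which $u^N$ has moved by more than $1$. Each such move has size at most $2$. If $j$ moves occur before $T$, at least $j-T/h$ of them last no longer than $h$. This has probability at most $2^je^{-MN(j-T/h)}$. It suffices to take $M>2\lambda+1$ and sum over $j$.
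\end{proof}

For $u\in C([0,T];\cU)$, define
\[J(u)=-\lim_{\delta\downarrow0}\limsup_{N\to\infty}\frac1N\log P\big(d(u^N,u)\le\delta\big).\]
Let $S_m$ be the set of $(t,x)$ such that $\pa_xu(t)$ has an atom of mass at least $m$ at $x$. It is compact, by upper semicontinuity. Finally, put
\[Q^N=\int_0^T\frac1N\sum_i\xi_i(t)^2dt.\]

\begin{lemma}\label{atoms}
Let $u\in C([0,T];\cU)$.

(a) For every $M$ there is $A$ such that $P(d(u^N,u)\le1,\ Q^N>A)\le e^{-MN}$ for large $N$.

(b) If $J(u)<\infty$, then $\rho=\pa_xu\in L^2$. Moreover, for each $m\in(0,1)$ there are smooth $\chi_n:[0,T]\times\TT\to[0,1]$, vanishing near $S_m$, such that
\begin{equation}\label{cap}
\iint\big(|\pa_t\chi_n|+|\pa_x\chi_n|^2\big)+\sup_t\int(1-\chi_n)\,dx\to0.
\end{equation}
\end{lemma}

\begin{proof}
(a) Choose $k$ so that $1\le u^N-k\le C$ on $[-1,2]$ whenever $d(u^N,u)\le1$. On this event $|\gamma(D_{i+1}/D_i)|\ge c\,\xi_{i+1}/N$. Take $\chi=1$ on an arc of length $\frac13$, with increments $O(1/N)$. The value of (\ref{sup}) for $s=0$, $t=T$ is then at least
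\[\exp\Big(c\int_0^T\sum_i\chi_i^2\xi_{i+1}^2dt-CN\Big).\]
Apply Markov's inequality for four arcs covering $\TT$.

(b) By (a), $u$ is a limit of realizations of $u^N$ with bounded $Q^N$. Hence $\rho\in L^2$.

Fix $A$, and let $\theta$ be given by Lemma \ref{sweep} for $m'=m/5$ and $A$. Tile $[0,T]\times\TT$ by a grid of rectangles of width $r$ and duration between $\theta r^2/8$ and $\theta r^2/4$. If $u$ $m'$-sweeps a rectangle, then by monotonicity all paths near $u$ $m'$-sweep its spatial middle half. So $u$ sweeps at most $2J(u)/(Ar)$ rectangles.

Suppose that $[s,s']\times B_0$ contains a point $(t,x)\in S_m$, and that its four neighbors over $B_{\pm1},B_{\pm2}$ are not swept. Then $\inf_{B_1}u(t)-\sup_{B_{-1}}u(t)\ge5m'$. Comparing with time $s$ on $B_{\pm1}$ gives $\inf_{B_2}u(s)-\sup_{B_{-2}}u(s)\ge3m'$. Comparing on $B_{\pm2}$ then shows that the five arcs carry mass at least $m'$ at every time in $[s,s']$. The integral of $\rho^2$ over this widened rectangle is therefore at least $c(m,\theta)r$.

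Widened rectangles overlap at most five times, so there are $O(1/r)$ of them. Their union thus has area $O(r^2)$, and the integral of $\rho^2$ over it tends to zero. Hence there are in fact $o(1/r)$ of them.

Altogether, $S_m$ meets at most $(10J(u)/A+o(1))/r$ rectangles. For each, take a Lipschitz cutoff that vanishes near it, equals $1$ outside a box of width $5r$ and duration $5r^2$, and has $\iint(|\pa_t\chi|+|\pa_x\chi|^2)\le Cr$. Take the minimum of these cutoffs and mollify. Letting $r\to0$ and then $A\to\infty$ gives (\ref{cap}).
\end{proof}

Away from large atoms a replacement estimate does hold. An update of $(i,i+1)$ changes $\xi_i$ by $\eta_i=\Theta s_i-\xi_i$. Writing $\EE_\Theta$ for the average over $\Theta$, we have
\[\EE_\Theta\eta_i=\tfrac12(\xi_{i+1}-\xi_i),\qquad q_i:=\EE_\Theta\eta_i^2=\tfrac13(\xi_i^2-\xi_i\xi_{i+1}+\xi_{i+1}^2).\]
Given $\ep>0$, put $l=\lfloor\ep N\rfloor$ and $\bar\xi_i=\frac1{2l}\sum_{1\le|k|\le l}\xi_{i+k}$. For a function $a(t,x)$ we write $a_i=a(t,i/N)$.

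\begin{lemma}\label{repl}
There is an absolute constant $C_0$ with the following property. Let $a$ be smooth with $|a|\le1$, let $m\in(0,1)$ and let $A\ge1$. For small $\ep$ and then large $N$, the probability that all of the following hold is at most $2e^{-AN}$:

(i) $Q^N\le A$;

(ii) $\pi_t^N([x-4\ep,x+4\ep])\le m$ for all $(t,x)\in\operatorname{supp}a$;

(iii) $\big|\int_0^T\frac1N\sum_ia_i(q_i-\xi_i\bar\xi_i)\,dt\big|>C_0Am$.
\end{lemma}

\begin{proof}
As in the duality of \cite{KMP}, $\cL$ preserves quadratic forms:
\[\cL\sum_{i,j}c(i,j)\xi_i\xi_j=\sum_{i,j}(\cA c)(i,j)\xi_i\xi_j.\]
Here $\cA$ generates the motion of two particles. When a bond rings, each particle on it goes to its left end with probability $\Theta$, independently given $\Theta$. Each particle alone is a simple random walk. Their distance moves from $0$ to $1$ and from $1$ to $0$ at rate $\frac23$, and makes every other unit step at rate $1$. Define
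\[\omega(k)=1_{k=0}+\frac1l\sum_{n=1}^l(n-|k|)^+,\qquad V=\frac12\sum_{i,j}a_i\,\omega(j-i)\,\xi_i\xi_j.\]
The function $\omega$ is supported in $|k|<l$, is bounded by $l+1$, and has increments at most $2$. From the rates above,
\[\cA\omega(k)=\tfrac1l1_{1\le|k|\le l}-\tfrac431_{k=0}+\tfrac131_{|k|=1}.\]
Further, $\cA(a_i\omega)-a_i\cA\omega$ is bounded by $C_a/N$ and supported in $|j-i|\le l+2$. Hence, for large $N$,
\[\Big|\cL V+\sum_ia_i(q_i-\xi_i\bar\xi_i)\Big|\le C_a\ep\sum_i\xi_i^2,\qquad|V|+|\pa_tV|\le C_a\ep N^3.\]

Let $c_{ij}=\frac12(a_i+a_j)\omega(j-i)$. An update $\xi\to\xi'$ of $(i,i+1)$ changes $V$ by
\[\tfrac12\eta_i\sum_j(c_{ij}-c_{i+1,j})(\xi_j+\xi_j').\]
For small $\ep$ we have $|c_{ij}-c_{i+1,j}|\le3$. This difference vanishes unless $i/N$ and $j/N$ lie within $3\ep$ of one point of the support of $a(t,\cdot)$. Under (ii), the jump of $X=\pm V/(mN^2)$ is therefore at most $3s_i/N\le3$.

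Now use the mean-one martingale
\[\exp\Big(X_t-X_0-\int_0^te^{-X}(\pa_r+N^2\cL)e^X\,dr\Big).\]
Under (i) and (ii), Taylor's formula bounds its logarithm at time $T$ below by
\[\pm\frac1m\int_0^T\sum_ia_i(q_i-\xi_i\bar\xi_i)\,dt-\frac{C_a\ep}mAN-CAN,\]
with $C$ absolute. Take $\ep\le m/C_a$ and $C_0=C+2$, and apply Markov's inequality for both signs.
\end{proof}

\section{Regularity of the Controlled Equation}

In this section we prove Theorem \ref{T1}. If $u$ has control $v$, then $(1-\ep)u+\ep x$ has control $v(1-\ep)\rho/((1-\ep)\rho+\ep)$. Thus
\begin{equation}\label{mix}
I\big((1-\ep)u+\ep x\big)\le I(u),
\end{equation}
and we may assume throughout the section that $I(u)<\infty$ and $\rho\ge\ep>0$.

We shall use the usual chain rule for bounded $D$ with $\nabla D\in L^2$ and $(\pa_t-\frac12\Delta)D\in L^1$, which follows by mollification. It applies to the distribution function, although not to $\rho$.

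\begin{lemma}\label{fisher}
We have $\iint|\pa_x\log\rho|^2<\infty$.
\end{lemma}

\begin{proof}
For $z=y-x\in(0,1)$, put $D(t,x,y)=u(t,y)-u(t,x)\in[\ep z,1]$ and $\mathbf v=(v(t,x),v(t,y))$. Then $\pa_tD=\frac12\Delta D-\mathbf v\cdot\nabla D$. Hence $f=\log(D/z)$ satisfies
\[\pa_tf=\tfrac12\Delta f+\frac{\pa_yf-\pa_xf}z+\tfrac12|\nabla f|^2-\mathbf v\cdot\nabla f-\frac{v(t,y)-v(t,x)}z.\]
Integrate over $x\in\TT$ at fixed $z$. The last term disappears, and $k(t,z)=\int f\,dx$ satisfies, in distributions,
\[\pa_tk\ge\frac1z\pa_z^2(zk)+\frac14\int|\nabla f|^2dx-2\int v^2dx.\]
Set $k(t,0)=\int\log\rho\,dx$. By Jensen's inequality, $\log\ep\le k\le0$, and $k(t,z)\ge k(t,0)$ for a.e.\ $t$. Also $k(t,z)\to k(t,0)$ as $z\to0$ for a.e.\ $t$. So
\[h(z)=z\int_0^T\big(k(t,z)-k(t,0)\big)dt\]
is nonnegative and is $o(z)$ at zero. It satisfies
\[h''(z)\le z\Big(\log\frac1\ep+2\iint v^2-\frac14\iint|\nabla f|^2\Big).\]
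If $\iint|\nabla f|^2$ tended essentially to infinity as $z\to0$, then $h$ would be strictly concave near zero. This is incompatible with $0\le h=o(z)$. So $\pa_x[f(t,x,x+z)]$ is bounded in $L^2$ along a sequence $z\to0$. Since $f(t,x,x+z)\to\log\rho$ in $L^1$, the lemma follows.
\end{proof}

Thus $\pa_tu=-w\rho$ with $w=v-\frac12\pa_x\log\rho\in L^2$, and
\[e(t)=\int\big(w^2+|\pa_x\log\rho|^2\big)dx=\int\frac{|\pa_tu|^2+|\pa_x^2u|^2}{|\pa_xu|^2}\,dx\]
is integrable. Note that $\frac12\int v^2dx\le e(t)$.

We will cut out the time intervals where $e$ is large and fill them with paths of bounded density. The cost of a filling is measured as follows. Let $\tau>0$, and let $U^0,U^1\in\cU$ have densities with $\log\rho^0,\log\rho^1\in H^1(\TT)$. Put
\begin{gather*}
\mu=U^0-U^1,\qquad R=\rho^0+\rho^1,\qquad Y=(\tau R^2+\mu^2)^{1/2},\\
g=|\pa_x\log\rho^0|+|\pa_x\log\rho^1|,\qquad G=\log\frac{Y^2}{4\tau\rho^0\rho^1}\ge0.
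\end{gather*}
Since $\mu'=\rho^0-\rho^1$,
\begin{equation}\label{G1}
\frac{\mu^2+\tau\mu'^2}{Y^2}=1-e^{-G}\le G\wedge1.
\end{equation}

\begin{lemma}\label{calib}
Suppose $U^0=u(s)$, $U^1=u(t)$ and $\tau=t-s$. Then, with $C$ absolute,
\[\int G\,dx\le C\Big(\int_s^te(r)\,dr+\tau\int|\pa_x\log\rho^0|^2dx\Big).\]
\end{lemma}

\begin{proof}
Keep $U^0$ and $\tau$ fixed, and regard $G$ as a function of $(x,U,b)$, where $U$ and $b$ stand for the values of $U^1$ and $\rho^1$. Let $H=\Phi_n(G)$, $n\ge1$. Here $\Phi_n$ is smooth and nondecreasing, equals the identity on $[0,n]$, is constant on $[n+1,\infty)$, and has two derivatives bounded uniformly in $n$. Then $H_b=0$ unless $b\in[1/M,M]$, for some $M=M_n$. We claim that, with $H$ evaluated at $(x,u(r,x),\rho(r,x))$,
\begin{equation}\label{chain}
\int H\,dx\Big|_{r=t'}=\int_s^{t'}\!\!\int w\rho\,\big(\pa_x[H_b]-H_U\big)dx\,dr
\end{equation}
whenever $u(t')$ is absolutely continuous.

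First replace the argument $\rho$ by $\rho_z(x)=(u(x+z)-u(x))/z$. Since $\pa_tu=-w\rho\in L^1$, the increment of $\int H\,dx$ over $[s,t']$ equals the right side of (\ref{chain}) with $\pa_x[H_b]$ replaced by $(H_b[x]-H_b[x-z])/z$. Let $g^*$ be one plus the spatial Hardy--Littlewood maximal function of $g$, formed with $\rho^1=\rho(r)$. Then $g^*\in L^2(dr\,dx)$, and
\[|\log\rho(x+y)-\log\rho(x)|\le|y|g^*(x).\]
The same holds for $\rho^0$. So $\rho_z(x)$ and $\rho_z(x-z)$ are both at least $c\rho(x)/(1+zg^*)$, and their logarithms differ by at most $2zg^*$.

The difference $H_b[x]-H_b[x-z]$ vanishes unless one of these two averages is at most $M$, and then $\rho(x)\le C_n(1+zg^*)$. It is also at most $C_n(1\wedge zg^*)$ in absolute value. To see this, first change $b$ to $\rho_z(x-z)$. The change in $(x,U)$ then matters only if $\rho_z(x-z)\le M$, in which case $U$ changes by at most $Mz$. The integrand is therefore dominated by $C_n|w|(g^*+\rho)$. Letting $z\to0$ proves (\ref{chain}), because $H=0$ at $r=s$.

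Direct differentiation gives, with $a=\rho^0$ and with $\mu$ as the third variable,
\[|H_{bb}|\le\frac C{b^2},\qquad|H_{ab}|\le\frac C{ab},\qquad|H_\mu|+b|H_{b\mu}|\le\frac{C|\mu|}{Y^2},\]
uniformly in $n$. Both $\rho$ and $|\mu'|$ are at most $Y/\sqrt\tau$, and $\mu^2/Y^2\le H$ by (\ref{G1}). So the integrand in (\ref{chain}) is at most
\[C|w|\big(g+\sqrt{H/\tau}\big)\le C\big(w^2+g^2+H/\tau\big).\]
Apply Gronwall's inequality on $[s,t]$ and let $n\to\infty$.
\end{proof}

The next lemma is a converse. Linear interpolation would cost a power of $|\mu|/(\sqrt\tau R)$, whereas $G$ allows only a logarithm. We obtain the logarithm by carrying the mass in narrow pulses. Such pulses appear in the physics of large currents \cite{MS,ZM}, and related compression waves are used by Michor and Mumford \cite{MM}.

\begin{lemma}\label{fill}
There are absolute constants $\tau_0,C$ with the following property. If $\tau\le\tau_0$ and $E:=\int(G+\tau g^2)dx\le1$, there is a path $W\in C([0,\tau];\cU)$ from $U^0$ to $U^1$, lying pointwise between them, such that
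\begin{gather}
\int_0^\tau\!\!\int\frac{|\pa_tW|^2+|\pa_x^2W|^2}{|\pa_xW|^2}\,dx\,dt\le CE,\label{F1}\\
\tfrac12(\rho^0\wedge\rho^1)\le\pa_xW\le CR+C|\mu|\big(\tau^{-1/2}+E/\tau\big).\label{F2}
\end{gather}
\end{lemma}

\begin{proof}
Put $p=\rho^0\wedge\rho^1$. Since $Y^2\le4\tau pRe^G\le4\sqrt\tau pYe^G$, we get from (\ref{G1}) that $\mu^2/(\tau p^2)\le16(e^{2G}-1)$. Thus
\begin{equation}\label{G2}
2\sqrt\tau\le Y/p\le4\sqrt\tau e^G,\qquad\log\Big(1+\frac{\mu^2}{\tau p^2}\Big)\le32G.
\end{equation}

\emph{Step 1: cells.} Fix a smooth $\zeta\ge0$ supported in $[-1,1]$ with $\sum_{k\in\ZZ}\zeta(\cdot-k)=1$. Fix $\kappa_0\in(0,1]$ with $\kappa_0\sum_k|\zeta'(\cdot-k)|\le\frac12$. By (\ref{G2}) and Jensen's inequality, $\int p/Y\ge c/\sqrt\tau$. If $\tau_0$ is small, we can therefore choose $\kappa\in[\kappa_0/2,\kappa_0]$ so that $\vartheta(x)=\kappa\int_0^xp/Y$ increases by an integer $n\ge3$ over a period.

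The functions $\zeta_k=\zeta(\vartheta-k)$, with $k$ taken modulo $n$, form a partition of unity on $\TT$. Each is supported in an arc $B_k$ on which $\vartheta$ increases by $2$, and almost every point lies in two arcs. Since $|p'|\le gp$ and $|Y'|/Y\le g+\tau^{-1/2}$,
\begin{equation}\label{zeta}
\sum_k|\zeta_k'|\le\frac p{2Y},\qquad|\zeta_k''|\le\frac{Cp}Y\big(g+\tau^{-1/2}\big).
\end{equation}
Let $b_k\ge\sqrt\tau$ be the length of $B_k$, and set
\[\phi_k=\int_{B_k}g^2,\quad E_k=\int_{B_k}(G+\tau g^2),\quad c_k=\frac{b_k}\tau+\phi_k,\quad K_k=c_k\sqrt\tau\ge1.\]
We omit the index $k$ from $b,\phi,c,K$ when a cell is fixed.

Jensen's inequality on $B_k$ and (\ref{G2}) give $\log(b/\sqrt\tau)\le C+b^{-1}\int_{B_k}G$. As $K=(b/\sqrt\tau)(1+\tau\phi/b)$, we get $\log K\le C+E_k/b$. Hence, for an absolute $K_0\ge3$,
\begin{equation}\label{dich}
K\le K_0\qquad\mbox{or}\qquad K>K_0\ \mbox{ and }\ b\log K\le2E_k.
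\end{equation}
We also need
\begin{equation}\label{tail}
c|\mu|e^{-K^2}\le Cp\quad\mbox{on }B_k.
\end{equation}
At some $x_0\in B_k$ we have $\vartheta'=2/b$, so $Y(x_0)\le bp(x_0)$. On $B_k$, each density varies by a factor of at most $e^{\sqrt{b\phi}}\le e^K$. Thus
\[|\mu|\le Y(x_0)+be^KR(x_0)\le Y(x_0)(1+Ke^K).\]
Since $cb\le K^2$, we obtain $c|\mu|/p\le K^2e^K(1+Ke^K)$, which implies (\ref{tail}).

\emph{Step 2: one pulse in each cell.} Let $\psi$ be the distribution function on $\RR$ whose density is proportional to $(e^{-|z|}-e^{-K^2})^+$. Uniformly in $K\ge1$,
\begin{equation}\label{psi}
\psi'+|\psi''|\le Ce^{-|z|},\qquad e^{-|z|}\le C\big(\min\{\psi',\psi,1-\psi\}+e^{-K^2}\big).
\end{equation}
Let $h$ vanish at the left end of $B_k$ and solve $h'=c\,S(c\mu/R)$, where $S(y)=(-1)\vee(y\wedge1)$. Then
\[|h|\le K^2,\qquad\mu h'\ge0,\qquad|h'|\le c\wedge\frac{c^2|\mu|}R,\qquad|h''|\le c^2+cg.\]
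On $[0,\tau]\times B_k$ define
\[z_k=h(x)+2K^2-4c^2t,\qquad X_k=\psi(z_k),\qquad W_k=U^1+\mu X_k.\]
Then $W_k(0)=U^0$, $W_k(\tau)=U^1$, and
\[\pa_xW_k=\psi\rho^0+(1-\psi)\rho^1+\mu h'\psi'\ge p.\]
If $c|\mu|\ge R$, the last term equals $c|\mu|\psi'$. Otherwise the first two terms sum to at least $c|\mu|\min\{\psi,1-\psi\}$. In both cases (\ref{tail}) and (\ref{psi}) yield
\begin{equation}\label{key}
c|\mu|e^{-|z_k|}\le C\,\pa_xW_k.
\end{equation}
Next, $\pa_tW_k=-4c^2\mu\psi'$ and
\[\pa_x^2W_k=\psi\,\pa_x\rho^0+(1-\psi)\pa_x\rho^1+2\mu'h'\psi'+\mu h'^2\psi''+\mu h''\psi'.\]
With (\ref{key}) and $|\mu'|\le R$, this gives
\begin{equation}\label{der}
|\pa_tW_k|+|\pa_x^2W_k|\le Cg\,\pa_xW_k+Cc^2|\mu|e^{-|z_k|}.
\end{equation}

\emph{Step 3: gluing.} Put $W=\sum_k\zeta_kW_k=U^1+\mu\sum_k\zeta_kX_k$. By (\ref{zeta}), $|\mu\sum_k\zeta_k'X_k|\le p/2$. Hence
\[\tfrac12\sum_k\zeta_k\pa_xW_k\le\pa_xW\le\tfrac32\sum_k\zeta_k\pa_xW_k.\]
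By (\ref{dich}), $c_k\le C(\tau^{-1/2}+E/\tau)$, and (\ref{F2}) follows.

The terms of $\pa_x^2W$ in which $\zeta_k$ is differentiated are
\[2\zeta_k'\mu'X_k,\qquad\zeta_k''\mu X_k,\qquad2\zeta_k'\mu\,\pa_xX_k.\]
Divide them by $\pa_xW\ge p/2$. By (\ref{G1}) and (\ref{zeta}), the first two are then at most $C(g+\sqrt{G/\tau})$. The third is at most $Cc_ke^{-|z_k|}|\mu|/Y$, and $|\mu|/Y\le1\wedge(c_k|\mu|/p)$. Together with (\ref{key}) and (\ref{der}), this shows that
\[\frac{|\pa_tW|+|\pa_x^2W|}{\pa_xW}\le C\Big(g+\sqrt{G/\tau}+\sum_k1_{B_k}c_k\Big[1\wedge\frac{c_k|\mu|}pe^{-|z_k|}\Big]\Big).\]
The first two terms contribute at most $CE$ to (\ref{F1}). For the $k$th term of the sum, change variables from $t$ to $z_k$ and use $\int_\RR(1\wedge ye^{-|z|})^2dz\le C\log(1+y^2)$. Its contribution is at most
\[C\int_{B_k}\log\Big(1+K_k^2\frac{\mu^2}{\tau p^2}\Big)dx.\]
By (\ref{G2}), the integral is at most $32K_0^2E_k$ in the first case of (\ref{dich}), and at most $32E_k+2b_k\log K_k\le36E_k$ in the second. Since $\sum_kE_k=2E$, we obtain (\ref{F1}).
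\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We truncate in time by a maximal function, in the manner of Acerbi and Fusco \cite{AF}. Extend $u$ by reflection to the time circle $\RR/2T\ZZ$. The relation $\pa_tu=-w\rho$ and the integrability of $e$ persist, and so does Lemma \ref{calib}. Let $O_\Lambda$ be the open set where the uncentered maximal function of $e$ exceeds $\Lambda$. The weak type inequality gives
\[\Lambda|O_\Lambda|\le C\int_{\{e>\Lambda/2\}}e\,dt\to0\qquad(\Lambda\to\infty).\]
Each $t\notin O_\Lambda$ is a limit of times at which $e\le\Lambda$. By lower semicontinuity, $\int|\pa_x\log\rho(t)|^2\le\Lambda$, and therefore $|\log\rho(t)|\le\sqrt\Lambda$.

Let $(s,t)$ be a component of $O_\Lambda$, of length $\tau$. Then $\int_s^te\le\Lambda\tau$. By Lemma \ref{calib}, the profiles $u(s),u(t)$ have $E\le C\Lambda\tau$. For large $\Lambda$, Lemma \ref{fill} thus applies to every component. Let $u^\Lambda$ be obtained by inserting the paths $W$. Since $W$ lies between $u(s)$ and $u(t)$, the path $u^\Lambda$ is continuous and $d(u^\Lambda,u)\to0$.

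For fixed $\Lambda$, the density of $u^\Lambda$ is bounded below by (\ref{F2}). It is also bounded above. Indeed, $|\mu'|\le R\le2e^{\sqrt\Lambda}$. If $|\mu|>\sqrt\tau$ at some point, then $\int G\ge c(\Lambda)\sqrt\tau$, which contradicts $\int G\le C\Lambda\tau$ for small $\tau$. So $|\mu|\le\sqrt\tau$ on all but finitely many components, and (\ref{F2}) gives a uniform bound.

The differences $W-u$ vanish at the ends of their intervals, and their time derivatives are summable in $L^1$. Hence the gluing creates no singular part of $\pa_tu^\Lambda$, and (\ref{F1}) gives
\[I(u^\Lambda)\le I(u)+C\Lambda|O_\Lambda|.\]
Finally, mollify $u^\Lambda$ in space and time. The resulting paths are regular and converge to $u^\Lambda$ in $d$. Their densities are uniformly bounded below and converge in measure, while $(\pa_t-\frac12\pa_x^2)$ applied to them converges in $L^2$. Their costs therefore tend to $I(u^\Lambda)$. A diagonal choice completes the proof.
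\end{proof}

\section{LDP for the Distribution Function}

For smooth $\ph$ on $[0,T]\times\TT$, put
\[\ell_\ph(u)=\Big[\int\ph\,(u-x)\,dx\Big]_{t=0}^{t=T}-\iint(\pa_t\ph+\tfrac12\pa_x^2\ph)(u-x).\]
When $\rho\in L^2$, let $I_\ph(u)=\ell_\ph(u)-\frac12\iint\ph^2\rho^2$. Equation (\ref{ctrl}) says that $\ell_\ph(u)=-\iint v\ph\rho$ for all $\ph$. By the Riesz representation theorem, for continuous $u$ with $\rho\in L^2$,
\begin{equation}\label{dual}
I(u)=\sup_\ph I_\ph(u),\qquad I(u)-I_\ph(u)=\frac12\iint(v+\ph\rho)^2.
\end{equation}
The second identity holds when $I(u)<\infty$ and $v$ is the minimal control.

Let $Z^\ph$ be the value at time $T$ of the mean-one exponential martingale associated with $\sum_{i=0}^{N-1}\ph_i(u_i-i/N)$. Summation by parts gives
\begin{equation}\label{Z}
\frac1N\log Z^\ph=\ell_\ph(u^N)-\int_0^T\frac1N\sum_i\Psi_i^\ph\,dt+O\Big(\frac{1+\sup_t\|u^N(t)\|}N\Big),
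\end{equation}
where $\Psi_i^\ph=N^2\,\EE_\Theta[e^{\ph_i\eta_i/N}-1-\ph_i\eta_i/N]$. Since $|\eta_i|\le s_i\le N$,
\begin{equation}\label{Psi}
\Psi_i^\ph\ge0,\qquad|\Psi_i^\ph-\tfrac12\ph_i^2q_i|\le C(\|\ph\|_\infty)\,\ph_i^2s_i^3/N.
\end{equation}

\begin{lemma}\label{mart}
Let $u$ be continuous with $J(u)<\infty$, let $\ph$ be smooth, and let $\kappa,M>0$. There are a smooth $\tilde\ph$ and $\delta>0$ with the following property. For large $N$, outside an event of probability at most $3e^{-MN}$, the inequality $d(u^N,u)\le\delta$ implies
\[\frac1N\log Z^\ph\le I_\ph(u)+\kappa,\qquad\frac1N\log Z^{\tilde\ph}\ge I_\ph(u)-\kappa.\]
\end{lemma}

\begin{proof}
Take $A\ge M\vee1$ from Lemma \ref{atoms}(a). Let $m\in(0,1)$, to be fixed at the end, and let $\chi_n$ be the cutoffs of Lemma \ref{atoms}(b). The term of $\ell_\ph(u)$ containing $\pa_x^2\ph$ equals $\frac12\iint\rho\,\pa_x\ph$. Since $u-x$ is bounded and $\rho\in L^2$, (\ref{cap}) gives
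\[\ell_{\chi_n\ph}(u)\to\ell_\ph(u),\qquad\iint\chi_n^2\ph^2\rho^2\to\iint\ph^2\rho^2.\]
Fix $\chi=\chi_n$ for which both errors are below $\kappa/4$. Put $\tilde\ph=\chi\ph$ and $a=\tilde\ph^2$.

The support of $a$ is compact and disjoint from $S_m$. By upper semicontinuity of the mass of closed arcs, condition (ii) of Lemma \ref{repl} holds whenever $\ep$ and $d(u^N,u)$ are small enough. Apply that lemma to $a/(1+\|\ph\|_\infty^2)$, and use (\ref{Psi}) with $s_i\le mN$ on the support of $a$. Outside an event of probability $3e^{-MN}$, we find that $Q^N\le A$ and that both
\[\int_0^T\frac1N\sum_i\Psi_i^{\tilde\ph}dt\qquad\mbox{and}\qquad\int_0^T\frac1N\sum_i\chi_i^2\Psi_i^\ph dt\]
are within $C(\|\ph\|_\infty)Am$ of $\frac12\int_0^T\frac1N\sum_ia_i\xi_i\bar\xi_i\,dt$.

As $N\to\infty$ and $d(u^N,u)\to0$, the last expression tends to
\[\frac12\iint a\,\rho\,\frac{u(t,x+\ep)-u(t,x-\ep)}{2\ep}.\]
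This follows from bounded convergence in $t$, because $\pa_xu(t)$ has no atoms for a.e.\ $t$. For small $\ep$, the limit is within $\kappa/8$ of $\frac12\iint a\rho^2$.

The constant $C(\|\ph\|_\infty)A$ does not depend on $m$ or $\chi$, so we can choose $m$ with $C(\|\ph\|_\infty)Am<\kappa/4$. Both assertions now follow from (\ref{Z}) and $\Psi_i^\ph\ge\chi_i^2\Psi_i^\ph$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{T2}]
Let $u$ be continuous with $J(u)<\infty$. Then $u(0)=F$ and $\rho\in L^2$. Since $\EE Z^{\tilde\ph}=1$, Lemma \ref{mart} gives
\[P\big(d(u^N,u)\le\delta\big)\le3e^{-MN}+e^{-N(I_\ph(u)-\kappa)}.\]
Hence $J(u)\ge I_\ph(u)$ for every $\ph$, and $J(u)\ge I(u)$ by (\ref{dual}). At a continuous path, the $d$-balls form a neighborhood base for the Skorokhod topology. Lemma \ref{tight} turns this local bound into the upper bound for closed sets.
\end{proof}

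\begin{lemma}\label{reg}
If $\bar u$ is regular and $u^N(0)\to\bar u(0)$, then for every $\delta>0$,
\[\liminf_{N\to\infty}\frac1N\log P\big(d(u^N,\bar u)\le\delta\big)\ge-I(\bar u).\]
\end{lemma}

\begin{proof}
Let $\bar\rho=\pa_x\bar u$ and $\ph=(\pa_t\bar u-\frac12\pa_x^2\bar u)/\bar\rho^2$, so that $I_\ph(\bar u)=I(\bar u)$. We first show that $I_\ph(u)<I(u)$ for every other $u$ with $u(0)=\bar u(0)$ and $I(u)<\infty$.

If equality holds, (\ref{dual}) gives $v=-\ph\rho$. The bounded function $D=u-\bar u$ then solves
\[\pa_tD=\tfrac12\pa_x^2D+\ph(\pa_xD)^2+2\ph\bar\rho\,\pa_xD,\qquad D(0)=0.\]
Let $\Phi(D)=\cosh(\lambda D)-1$ with $\lambda>2\|\ph\|_\infty$, so that $|\ph\Phi'|\le\frac12\Phi''$. The chain rule and an integration by parts give $\frac d{dt}\int\Phi(D)\le C\int\Phi(D)$. Hence $D=0$.

Define $d\tilde P=Z^\ph dP$. By (\ref{mom}), (\ref{Z}) and (\ref{Psi}), $\EE(Z^\ph)^2\le e^{CN}$. Thus for every event $\Omega'$,
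\begin{equation}\label{CS}
\tilde P(\Omega')\le e^{CN}P(\Omega')^{1/2}.
\end{equation}
Every path $u\ne\bar u$ has a neighborhood whose $\tilde P$-probability tends to zero. If $u$ is discontinuous or $J(u)=\infty$, this follows from (\ref{CS}). Otherwise it follows from (\ref{CS}), the first inequality of Lemma \ref{mart} with $M$ large, and $I_\ph(u)<I(u)\le J(u)$. By (\ref{CS}) and exponential tightness, $u^N\to\bar u$ in $\tilde P$-probability. In particular $J(\bar u)<\infty$, again by (\ref{CS}).

Now apply Lemma \ref{mart} at $\bar u$. For each $\kappa>0$, with $\tilde P$-probability tending to one,
\[d(u^N,\bar u)\le\delta\qquad\mbox{and}\qquad Z^\ph\le e^{N(I(\bar u)+\kappa)}.\]
The $P$-probability of this event is therefore at least $\frac12e^{-N(I(\bar u)+\kappa)}$ for large $N$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{T2}]
Let $u(0)=F$ and $I(u)<\infty$. Since (\ref{sde}) obeys the maximum principle, replacing $u_i(0)$ by $(1-\ep)u_i(0)+\ep i/N$ changes the whole solution by at most $C\ep$. In view of (\ref{mix}), we may assume that $\rho\ge\ep$.

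Let $P_t$ be the heat semigroup. For small $\sigma>0$, consider the path equal to $P_tF$ on $[0,\sigma]$, to $P_{2\sigma-t}F$ on $[\sigma,2\sigma]$, and to $u(t-2\sigma)$ afterwards. It converges to $u$ as $\sigma\to0$. Its density is in $L^2$, since $\int|\pa_xP_tF|^2dx\le Ct^{-1/2}$. The first piece costs nothing, and the second costs
\[\frac12\int_0^\sigma\!\!\int|\pa_x\log\pa_xP_tF|^2dx\,dt=k(\sigma)-k(0+),\qquad k(t)=\int\log\pa_xP_tF\,dx.\]
This tends to zero, because $k$ is nondecreasing with values in $[\log\ep,0]$. So we may also assume that $u(t)=P_tF$ on $[0,\sigma]$.

Fix $\delta,\kappa>0$. The heat flow is the only path from $F$ of zero cost, so by the upper bound $u^N$ converges to it in probability. In $\cU$, convergence to a continuous function is uniform. Hence, with probability tending to one, $u^N$ is within $\delta$ of $u$ on $[0,\sigma]$ and $\|u^N(\sigma)-u(\sigma)\|_\infty\le\delta$.

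Theorem \ref{T1}, applied on $[\sigma,T]$, gives a regular $\bar u$ within $\delta$ of $u$, with $\|\bar u(\sigma)-u(\sigma)\|_\infty\le\delta$ and $I(\bar u)\le I(u)+\kappa$. Start a second solution of (\ref{sde}) at time $\sigma$ from $\bar u(\sigma,i/N)$, with the same noise. It is independent of the past. By Lemma \ref{reg}, it stays within $\delta$ of $\bar u$ with probability at least $e^{-N(I(u)+2\kappa)}$ for large $N$. The maximum principle then yields
\[\liminf_{N\to\infty}\frac1N\log P\big(d(u^N,u)\le5\delta\big)\ge-I(u)-2\kappa.\]
This is the lower bound. The matching local bounds show that the rate function is lower semicontinuous, and exponential tightness shows that it is good.
\end{proof}

\section{LDP for the Energy Measure}

It remains to differentiate the distribution function and to identify the resulting rate function.

\begin{proof}[Proof of Theorem \ref{T3}]
Choose the additive constant in $u^N(0)$ so that $\int_0^1u^N(0,x)\,dx=0$. Then $u^N(0)\to F$, where $F$ is the primitive of $\nu$ with mean zero on $(0,1)$. Integration by parts shows that $u\mapsto\pa_xu$ is continuous from $\cU$ to $\mathcal P(\TT)$. By Theorem \ref{T2} and the contraction principle, $\{\pi^N\}$ satisfies the LDP with good rate function
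\[\tilde{\mathcal I}(\pi)=\inf\{I(u):\ u(0)=F,\ \pa_xu=\pi\}.\]
This is infinite unless $\pi$ is continuous, starts from $\nu$, and has a density $\rho\in L^2$. Assume these three conditions.

If $\pa_xu=\pi$ and $u$ has control $v$, then $L_H(\pi)=\iint v\rho\,\pa_xH$ for all $H$. Hence $\mathcal I(\pi)\le\frac12\iint v^2$, and so $\mathcal I\le\tilde{\mathcal I}$.

Conversely, suppose $\mathcal I(\pi)<\infty$. The Riesz representation theorem gives $v\in L^2$ with $L_H(\pi)=\iint v\rho\,\pa_xH$ for all $H$, and $\frac12\iint v^2=\mathcal I(\pi)$. Let $u(t)$ be the primitive of $\pi_t$ determined by
\[\int_0^1u(t,x)\,dx=-\int_0^t\!\!\int v\rho\,dx\,ds.\]
Then $u$ is continuous and $u(0)=F$. The distribution $\pa_tu-\frac12\pa_x^2u+v\rho$ has zero spatial derivative and zero spatial mean, so it vanishes. Therefore $\tilde{\mathcal I}(\pi)\le I(u)\le\mathcal I(\pi)$. This proves (\ref{rate}), and shows that it coincides with the functional in (\ref{pred}).
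\end{proof}

\end{document}
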